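# Universality of β-ensembles with arbitrary weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every β > 0 we prove that the β-ensemble of a fixed measure μ converges locally to the Sine$_\beta$ process at every point where μ has a finite positive derivative. The only global assumption is an exponential moment. We prove the analogous theorem at a hard edge, and a bulk theorem for varying weights with a merely continuous potential. All correlation functions and Janossy densities converge locally uniformly. Results of this generality were known only for β = 2.

## 1. Introduction

Fix β > 0 and a measure μ on ℝ. The β-ensemble of μ is the law
$$Z^{-1}|\Delta(x)|^\beta\,d\mu(x_1)\cdots d\mu(x_n),\qquad \Delta(x)=\prod_{i<j}(x_j-x_i).$$
Its correlation functions relative to μ are
$$\rho_{n,k}(z_1,\dots,z_k)=\frac{n!}{(n-k)!\,Z}\int|\Delta(z_1,\dots,z_k,y)|^\beta\,d\mu^{\otimes(n-k)}(y).\tag{1.1}$$
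The Janossy density $J^I_{n,k}$ of an interval $I$ is defined by restricting the integral to $(\mathbb R\setminus I)^{n-k}$. Both formulas make sense for complex $z_i$.

Borodin and Soshnikov [BS] (β = 2) and Soshnikov [So] (β = 1, 4) found exact formulas for the Janossy densities, valid for an arbitrary weight. We determine the large-$n$ limits of these densities for arbitrary weights and all β.

### Previous results

For **β = 2** the fixed-measure problem is solved. Lubinsky [Lu] proved bulk universality for regular measures with a locally continuous positive density. Eichinger, Lukić and Simanek [ELS] removed the regularity assumption. Eichinger, Lukić and Woracek [ELW] found the optimal local conditions, which are (B) and (H) below. Levin and Lubinsky [LL] treated varying weights. These proofs rely on the Christoffel–Darboux kernel.

For **β ≠ 2**, all universality theorems I know require a smooth potential.

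- For β = 1, 4, polynomial potentials were treated in [DG, DGKV].
- For general β, Valkó and Virág [VV] constructed Sine$_\beta$ as the bulk limit of the Gaussian ensemble. Bourgade, Erdős and Yau [BEY] proved bulk universality for analytic and then $C^4$ regular one-cut potentials. See also [Sh, BFG].
- Recent characterizations of Sine$_\beta$ use loop equations [BH] or the DLR equations of [DHLM]; see [A, CL]. The universality results drawn from them use local laws for smooth potentials.
- At the hard edge, Ramírez and Rider [RR] found the Laguerre limit. Rider and Waters [RW] proved its universality for β ≥ 1 and polynomial $V$ with $V(x^2)$ uniformly convex.

### Results

Fix $\xi\in\mathbb R$ and suppose $m(\varepsilon):=\mu([\xi,\xi+\varepsilon])>0$ for all ε > 0. Consider the following conditions, required for every $t>0$ as $\varepsilon\downarrow0$.

**(B)** $\mu([\xi,\xi+t\varepsilon])/m(\varepsilon)\to t$ and $\mu([\xi-t\varepsilon,\xi])/m(\varepsilon)\to t$. In this case put κ = 1 and $d\nu=dx$ on ℝ.

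**(H)** $\operatorname{supp}\mu\subset[\xi,\infty)$ and $m(t\varepsilon)/m(\varepsilon)\to t^\kappa$ for some κ > 0. In this case put $d\nu=\kappa x^{\kappa-1}dx$ on $[0,\infty)$.

We normalize Sine$_\beta$ to have intensity one. Let Bessel$_{\beta,\kappa}$ be the hard-edge limit [RR] for the weight $x^{\kappa-1}e^{-x}$, dilated so that its one-point function relative to ν equals 1 at the origin. The proof shows that this normalization is possible.

**Theorem 1.** *Let β > 0 and $\int e^{c|x|}d\mu<\infty$ for some $c>0$. Assume (B) or (H). Then $r_n:=\rho_{n,1}(\xi)\to\infty$. Choose $\varepsilon_n\to0$ with $r_nm(\varepsilon_n)\to1$. Then $\{(x_j-\xi)/\varepsilon_n\}$ converges in law to Sine$_\beta$ in case (B), and to Bessel$_{\beta,\kappa}$ in case (H).*

*Moreover, for each $k$ and each nondegenerate compact interval $I\subset\operatorname{supp}\nu$, the functions*
$$r_n^{-k}\rho_{n,k}(\xi+\varepsilon_nt),\qquad r_n^{-k}J_{n,k}^{\,\xi+\varepsilon_nI}(\xi+\varepsilon_nt)$$
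*converge uniformly on $I^k$ to the correlation functions and Janossy densities of the limit relative to ν.*

Condition (B) holds whenever μ has a derivative $\mu'(\xi)\in(0,\infty)$, and then one can take $1/\varepsilon_n=\mu'(\xi)r_n$. So **for every measure with an exponential moment and every β, universality holds at almost every point where the absolutely continuous part has positive density.** The measure may have a singular part and a nowhere dense support.

Condition (B) is sharp. Suppose that $\varepsilon_n\to0$ with $\varepsilon_n/\varepsilon_{n+1}$ bounded, that $r_n^{-1}\rho_{n,1}(\xi+\varepsilon_nt)\to1$ locally uniformly, and that expected counts converge to those of Sine$_\beta$. Then $r_n\mu(\xi+\varepsilon_n\,\cdot)$ tends to Lebesgue measure, which implies (B).

**Theorem 2.** *Let $V$ be continuous on a closed interval Σ, with $\liminf_{|x|\to\infty}V(x)/\log|x|>1$ if Σ is unbounded. Let $w$ be bounded and positive almost everywhere on Σ. Let σ be the probability measure on Σ minimizing $-\iint\log|x-y|\,d\sigma\, d\sigma+2\int V d\sigma$.*

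*Suppose σ has a density σ′ near ξ, and that σ′ and $w$ are continuous and positive at ξ. Then for every β > 0, in the β-ensemble of $e^{-\beta nV}w\,dx$, the process $\{n\sigma'(\xi)(x_j-\xi)\}$ converges in law to Sine$_\beta$. Its correlation functions and Janossy densities converge locally uniformly.*

Nothing is assumed about the number of cuts or the behaviour of σ at its edges, and there is no averaging over ξ. Soft edges are not treated in this paper.

### Method

We use no local law. An exchange inequality for the Lagrange polynomials of the random points shows that the characteristic polynomial has subsequential limits in the Cartwright class, with a *deterministic* exponential type. Their zero sets are Gibbs states, which we then identify.

The exchange identity comes from work of Ameur [Am, AMR]. The use of normal families follows Lubinsky [Lu]. Lemma 8 is a quantitative form of Krein's theorem on entire functions whose reciprocals are sums of simple fractions [Le].

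Lemmas 4 and 5 are variants of results in [A, CL]. Those papers assume energy or variance bounds, whereas we have almost sure bounds, so we give proofs. Lemma 4 uses the method of Fröhlich and Pfister [FP]. Lemma 5 uses convexity in ordered coordinates, as in [BEY, EHL, A].

Throughout, $n$ is large, $C$ and $c$ are positive constants independent of $n$, and $K$ denotes a finite constant that may be random. We write $N(R)$ for the number of points in $[-R,R]$. We often use that $|P(x+iy)|$ increases with $|y|$ when the polynomial $P$ has only real zeros.

## 2. Compactness

Let $\nu_n$ be measures, let $b_n\in\mathbb R$, and let $X_n=\{x_1,\dots,x_n\}$ be the β-ensemble of $e^{\beta b_nx}d\nu_n$. Write $\rho_k$ for its correlation functions relative to $\nu_n$, that is, (1.1) multiplied by $|e^{b_n\sum z_i}|^\beta$.

Fix $p\ge1$ and put $\omega(x)=(1+x^2)^{-p}$. Define
$$E_n=\{e^{b_nz}Q(z):Q\in\mathbb R[z],\ \deg Q<n\},\qquad \|q\|_n^\beta=\int|q|^\beta\omega\,d\nu_n.$$
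A sequence $q_n\in E_n$ is *bounded* if $\sup\|q_n\|_n<\infty$. A *limit function* is a nonzero locally uniform limit of a subsequence of a bounded sequence. We assume:

- **(A1)** $\nu_n\to\nu$ vaguely, with ν as in (B) or (H), and $\nu_n([-R,R])\le\exp(CR^{3/2})$ for $R\ge1$.
- **(A2)** $|q(z)|\le C\exp(C|z|^{3/2})\|q\|_n$ for all $q\in E_n$ and $z\in\mathbb C$.
- **(A3)** Some bounded sequence converges locally uniformly to a function $f_0\not\equiv0$.

By taking real and imaginary parts, (A2) extends to complex $Q$.

Let $F_n$ be the positive multiple of $e^{b_nz}\prod(z-x_j)$ with $|F_n(i)|=1$, and set
$$\ell_j(z)=\frac{F_n(z)}{F_n'(x_j)(z-x_j)}\in E_n .$$
Replacing $x_j$ by $z$ multiplies the weight of a configuration by $|\ell_j(z)|^\beta$. Integrating gives the **exchange inequality**
$$\mathbb E\sum_j g(x_j)|\ell_j(z)|^\beta\le\rho_1(z)\int g\,d\nu_n\qquad(g\ge0,\ z\in\mathbb C).\tag{2.1}$$
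It is an inequality only because configurations with coincident points do not contribute on the left.

**Proposition 3.** *Assume (A1)–(A3), and put $d=\lceil3+2p/\beta\rceil$. Every subsequence has a further subsequence along which $(F_n,X_n)$ converges in law to $(F,X)$, where $F\not\equiv0$ is real entire and $X\subset\mathbb R$ is its zero set. Along this subsequence the following hold.*

*(a) Correlation functions and Janossy densities relative to $\nu_n$ converge, in the sense of Theorem 1, to continuous versions of those of $X$ relative to ν.*

*(b) Almost surely, each $x\in X$ is a simple zero and $F(z)/(z-x)$ is a limit function.*

*(c) For each limit function $f$, almost surely $|f(z)|\le K(1+|z|)^d|F(z)|$ on $\operatorname{Im}z\ge1$.*

*(d) Let $I=[-L,L]$, with $L$ outside a countable set, and let $G=F/\prod_{x\in X\cap I}(z-x)$. The law of $X$ is unchanged if its $k$ points in $I$ are resampled from the law on $I^k$ proportional to $|\Delta(u)|^\beta\prod|G(u_i)|^\beta d\nu(u_i)$.*

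*(e) For each γ > 0, the quantity $\tau_\gamma(F):=\limsup_{y\to\infty}y^{-\gamma}\log|F(iy)|$ is almost surely constant. It vanishes if $X=\emptyset$.*

**Proof.** *Step 1: moments.* Let $M=\mathbb E\sum\omega(x_j)\le n$. Integrating (2.1) in $z$ against $\omega\,d\nu_n$ gives
$$\mathbb E\sum_j g(x_j)\|\ell_j\|_n^\beta\le M\int g\,d\nu_n.\tag{2.2}$$
If $|x_j|\le R$, then $|\ell_j(x_j+4iR)|\ge2^{N(R)-1}$. So (A1), (A2) and (2.2) yield, for $R\ge1$,
$$\mathbb E\,2^{\beta N(R)}\le(1+M)\exp(CR^{3/2}).$$
By Jensen's inequality, $\mathbb EN(R)\le CR^{3/2}+C\log(1+M)$. Summing over dyadic $R$ gives $M\le C+C\log(1+M)$. Hence $M\le C$, and
$$\|N(R)\|_{L^k}\le C_kR^{3/2}\qquad(k\ge1).\tag{2.3}$$

*Step 2: equicontinuity.* By (1.1), $\rho_k(z)=\int|D(z;y)|^\beta d\lambda(y)$, where λ is a positive measure and $D$ lies in the complexification of $E_n$ in each variable $z_i$. Applying (A2) in each variable gives
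$$\int\sup_{|z_i|\le R}|D(z;y)|^\beta d\lambda(y)\le C_{R,k}\,\mathbb E\Big(\sum\omega(x_j)\Big)^k\le C'_{R,k}.$$
By Cauchy's estimates, the $\rho_k$ are locally bounded and locally Hölder of exponent $\min(1,\beta)$, uniformly in $n$. Restricting λ gives the same for Janossy densities. Together with (A1) and the uniform integrability from (2.3), this proves (a) whenever $X_n$ converges in law.

*Step 3: domination.* Let $q_n$ be bounded. By (2.1) with $z=i$, the variable
$$B_n=\sum_j\omega(x_j)|q_n(x_j)\ell_j(i)|^\beta$$
has bounded expectation. Put $T(z)=\prod_{l=1}^d(z+il)$. The rational function $q_n/(F_nT)$ vanishes at infinity and has simple poles. Its residue at $x_j$ has modulus
$$|q_n(x_j)\ell_j(i)|\,\frac{|x_j-i|}{|T(x_j)|}\le\frac{B_n^{1/\beta}}{1+x_j^2}.$$
Its residues at the points $-il$ are bounded, by (A2) and $|F_n(-il)|\ge1$. The partial fraction expansion therefore gives
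$$|q_n(z)|\le D_n(1+|z|)^d|F_n(z)|\qquad(\operatorname{Im}z\ge1),\tag{2.4}$$
where the random variables $D_n$ are tight.

*Step 4: tightness.* For a real number $\theta_n$ we have
$$F_n(z)=F_n(i)\,e^{\theta_n(z-i)}\prod_{x\in X_n}\frac{z-x}{i-x}\exp\frac{(z-i)x}{1+x^2}.\tag{2.5}$$
The factors are $1+O(x^{-2})$, locally uniformly in $z$. So the product is a continuous function of the configuration on each vaguely compact set $\{\sum(1+|x|)^{-7/4}\le C\}$. By (2.3), this sum has bounded expectation.

Apply (2.4) to the sequence in (A3), at two points where $f_0\ne0$ and whose real parts have opposite signs. This shows that $\theta_n$ is tight. Hence $(F_n,X_n)$ is tight, and its limits satisfy (2.5) as well. Letting $n\to\infty$ in (2.4) proves (c).

*Step 5: the remaining claims.* By (2.2), $\sum e^{-x_j^2}\|\ell_j\|_n^\beta$ is tight. By Skorokhod's theorem we may assume that it converges almost surely, together with $(F_n,X_n)$.

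Given $x\in X$, choose $x_j\in X_n$ tending to $x$. The corresponding $\ell_j$ form a bounded sequence. By (A2), a subsequence converges to some ℓ with $\ell(x)=1$. Then $F=F'(x)(z-x)\ell$, which proves (b).

The invariance in (d) holds for each $n$, with $F_n$ and $\nu_n$. It passes to the limit whenever $F(\pm L)\ne0$ almost surely.

Finally, let $\tau^*$ be the supremum of 0 and of $\tau_\gamma(f)$ over all limit functions $f$. This number is deterministic. Applying (c) to countably many $f$ gives $\tau_\gamma(F)\ge\tau^*$ almost surely. If $X\neq\emptyset$, the reverse inequality follows from (b). If $X=\emptyset$, then $|F(iy)|=1$ by (2.5). This proves (e). ∎

## 3. Gibbs states on the line

Call a simple point process $X$ a *Gibbs state* if it has two properties.

1. Almost surely $N(R)=O(R)$ and $\lim_R\sum_{0<|x|<R}1/x$ exists.
2. For arbitrarily large $I=[-L,L]$, given $X\setminus I$ and the number of points in $I$, those points have Lebesgue density proportional to
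$$|\Delta(u)|^\beta\prod_i\ \lim_{R\to\infty}\prod_{x\in X,\ L<|x|<R}|1-u_i/x|^\beta .$$

Dilates of Gibbs states are Gibbs states.

**Lemma 4.** *Every Gibbs state is stationary.*

**Proof.** Fix $t\in\mathbb R$ and a smooth χ equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. Put $\langle x\rangle=\max(1,|x|)$ and $\eta(x)=\chi(M^{-1}\log\langle x\rangle)$. For large $M$, the maps $T_\pm x=x\pm t\eta(x)$ are diffeomorphisms.

Let $\eta[x,y]$ be the divided difference, with $\eta[x,x]=\eta'(x)$. A change of variables in an interval containing $\operatorname{supp}\eta$ gives $\mathbb E\Phi(X)=\mathbb E[\Phi(T_\pm X)W_\pm]$ for bounded Φ, where
$$W_\pm=\prod_x(1\pm t\eta'(x))\prod_{x<y}(1\pm t\eta[x,y])^\beta .$$
The second product is a principal value. In particular $\mathbb EW_\pm=1$.

For $|x|\le|y|$ we have
$$|\eta[x,y]|\le C\,\frac{1+\log(\langle y\rangle/\langle x\rangle)}{M\langle y\rangle},$$
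and the left side vanishes if $|x|\ge e^{2M}$. Group the points by the integer part of $\log\langle x\rangle$ and use $N(R)=O(R)$. This gives
$$\sum_{x,y\in X}\eta[x,y]^2\le\frac K{M^2}\sum_{0\le a\le 2M}\ \sum_{b\ge a}e^{a-b}(2+b-a)^2\longrightarrow0 .$$
Hence $W_+W_-\to1$ almost surely. By Fatou's lemma,
$$\mathbb E(\sqrt{W_+}-\sqrt{W_-})^2=2-2\,\mathbb E\sqrt{W_+W_-}\to0.$$
So $W_+\to1$ in probability, and therefore in $L^1$. If Φ depends only on a bounded window, then $\Phi(T_+X)=\Phi(X+t)$ for large $M$. Thus $\mathbb E\Phi(X)=\mathbb E\Phi(X+t)$. ∎

**Lemma 5.** *There is at most one Gibbs state, in law, whose points $\dots<x_{-1}<0\le x_0<\cdots$ almost surely satisfy $x_k=k+o(|k|^{1/4})$.*

**Proof.** Let $\Lambda=\{1,\dots,N\}$ and $\varphi(t)=t-1-\log t$, a nonnegative convex function. Given $(x_k)_{k\notin\Lambda}$, the ordered points with labels in Λ have density proportional to $e^{-\beta H}$, where
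$$H(u)=\sum_{i<j,\ \{i,j\}\cap\Lambda\ne\emptyset}\varphi\Big(\frac{u_j-u_i}{j-i}\Big),\qquad u_k=x_k\ \text{ for }k\notin\Lambda .$$
Indeed, the linear terms contribute only a constant, since $\sum_{j\ne i}1/(j-i)=0$ as a principal value.

Put $h=N^{1/4}$ and $M=\lceil10h\rceil$. Call the labels $M+1,\dots,N-M$ the *core*, and the other labels of Λ the *buffers*. Let $\mathcal G$ be the convex set of increasing core vectors with $|u_i-i|\le h$. Let $H_0$ be the part of $H$ coming from pairs inside the core. Let $\gamma_N$ be the probability measure on $\mathcal G$ with density proportional to $e^{-\beta H_0}$. It does not depend on the Gibbs state.

Let $\Omega_N$ be the event that $|x_k-k|\le\max(N,|k|)^{1/4}$ for all $k\notin\Lambda$. With probability tending to one, $\Omega_N$ holds and the core lies in $\mathcal G$. We claim that, uniformly in $S\subset\mathcal G$,
$$\mathbb P(\Omega_N,\ \text{core}\in S)\le e^{o(N)}\gamma_N(S).\tag{3.1}$$

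To prove this, fix an exterior configuration in $\Omega_N$. Since $H\ge H_0$, the unnormalized weight of $\{\text{core}\in S\}$ is at most $(2M)^{2M}\int_Se^{-\beta H_0}$.

For a lower bound on the normalization, take any core in $\mathcal G$. Place each buffer point within $1/10$ of the linear interpolation between the core and the nearest exterior point. All gaps adjacent to buffer points then exceed $1/2$.

At label distance $r$, at most $C(h+\min(r,N))$ pairs contribute to $H-H_0$. Each contributes at most $Ch/r+\log 2r$ if $r\le10h$, and at most $C\max(N,r)^{1/2}r^{-2}$ otherwise. Thus $H-H_0\le CN^{1/2}\log N$. The normalization is therefore at least $5^{-2M}e^{-o(N)}\int_{\mathcal G}e^{-\beta H_0}$, and (3.1) follows.

Let $s_i(u)=\log(u_{i+1}-u_i)$. Using convexity for all pairs, and the exact defect for neighbouring pairs, we get
$$H_0\Big(\frac{u+v}2\Big)\le\frac{H_0(u)+H_0(v)}2-D(u,v),\qquad D(u,v)=\sum_i\log\cosh\frac{s_i(u)-s_i(v)}2 .$$
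The Prékopa–Leindler inequality now gives
$$\gamma_N(S)\,\gamma_N(S')\le\exp\Big(-2\beta\inf_{S\times S'}D\Big).\tag{3.2}$$

Let Ψ be a bounded Lipschitz function of finitely many consecutive $s_i$, and let $A_N$ be its average along the core. By Lemma 4 and the ergodic theorem, each state under consideration has intensity one, and $A_N$ converges almost surely. The mean of the limit is the Palm expectation of Ψ.

Suppose two states give different Palm expectations. Then there are $a<b$ such that $\{A_N\le a\}$ has probability bounded below in one state, and $\{A_N\ge b\}$ has probability bounded below in the other. By (3.1) and (3.2), these sets contain vectors $u$ and $v$ with $D(u,v)=o(N)$. But this forces $A_N(u)-A_N(v)\to0$, a contradiction.

So the Palm measures agree, and by Palm inversion the laws agree. ∎

We denote the state of Lemma 5 by $\Pi_\beta$. Section 6 shows that it exists and equals Sine$_\beta$.

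## 4. Identifying the limits

We use the following classical facts ([Le, Lectures 16–17], [Bo, Chapter 6]).

**(C)** Let $f\not\equiv0$ be real entire of exponential type τ, with $\int_{|x|>1}|f|^\beta|x|^{-A}dx<\infty$ for some $A$. Then
$$|f(z)|\le K(1+|z|)^Ke^{\tau|\operatorname{Im}z|}.$$
To see this, divide out enough zeros and apply the Plancherel–Pólya theorem; if $f$ has finitely many zeros, it is a polynomial. In particular, τ = 0 implies that $f$ is a polynomial.

Thus $f$ is in the Cartwright class, so its indicator is $\tau|\sin\theta|$ and
$$f(z)=c'z^l\lim_{R\to\infty}\prod_{0<|x|<R}(1-z/x),$$
the product being over its zeros. If the zeros are real, each of $[0,R]$ and $[-R,0]$ contains $\tau R/\pi+o(R)$ of them.

By (A1), every limit function satisfies $\int|f|^\beta\omega\,d\nu<\infty$.

**Proposition 6 (bulk).** *In Proposition 3, suppose that ν is Lebesgue measure, that all limit functions have exponential type, and that $f_0$ is a multiple of $\cos\tau_0z$ with $\tau_0\ge0$. Let $\tau=\tau_1(F)$. If τ = 0, then $X$ is empty. Otherwise $(\tau/\pi)X$ has law $\Pi_\beta$.*

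**Proof.** By (b), the facts (C) apply to $F$ when $X\ne\emptyset$. So τ is finite, and (d) and the product formula show that $X$ is a Gibbs state. If τ = 0, then $X$ is finite and stationary, hence empty.

Let τ > 0. By (c) with $f=f_0$, the harmonic function $\log|F(z)|+d\log|z+i|+K$ is positive on $\operatorname{Im}z>1$. By its Herglotz representation, it is at least $\tau(\operatorname{Im}z-1)$. Combined with (C), this gives
$$\big|\log|F(z)|-\tau\operatorname{Im}z\big|\le K\log(2+|z|)\qquad(\operatorname{Im}z\ge1).$$
The gradient estimate for harmonic functions then gives
$$|F'(z)/F(z)+i\tau|\le K\log(2+|z|)/\operatorname{Im}z\qquad(\operatorname{Im}z\ge2).\tag{4.1}$$

By (2.5),
$$-\operatorname{Im}\frac{F'}{F}(t+2i)=\sum_{x\in X}\frac{2}{(t-x)^2+4}.$$
Hence $[t,t+1]$ contains $O(\log(2+|t|))$ points. Now integrate (4.1) from $2i$ to $R+2i$ along the other three sides of the square above this segment. We obtain
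$$\sum_{x\in X}\int_0^R\frac{2\,dt}{(t-x)^2+4}=\tau R+O(\log^2R).$$
A point with $|x|\le2R$ contributes $\pi1_{[0,R]}(x)+O\big((1+|x|)^{-1}+(1+|x-R|)^{-1}\big)$. Any other point contributes $O(R/x^2)$. Therefore
$$\#(X\cap[0,R])=\tau R/\pi+O(\log^2R),$$
and likewise for $[-R,0]$. Since τ is deterministic by (e), Lemma 5 applies to $(\tau/\pi)X$. ∎

**Proposition 7 (hard edge).** *In Proposition 3, suppose that ν is as in (H) and that each limit function satisfies $|f(z)|\le Ke^{K\sqrt{|z|}}$. Then either $X$ is almost surely empty, or it is a deterministic dilate of a process whose law depends only on β and κ.*

**Proof.** By (a), $X\subset(0,\infty)$. Suppose $X\ne\emptyset$. By (b) and Hadamard's theorem, $F=F(0)\prod(1-z/x_k)$. Also (C) applies to $F(z^2)$. Its indicator in the direction $\pi/4$ shows that its type is $\tau=\sqrt2\,\tau_{1/2}(F)$, which is deterministic by (e).

If τ = 0, then $X$ is finite. For $k\ge1$ and $L>L_0$, property (d) and scaling give
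$$\mathbb P(\#X=k,\ X\subset[0,L_0])\le(L_0/L)^{\kappa k}.$$
Letting $L\to\infty$ shows that $X$ is empty.

If τ > 0, then (C) gives $x_k\sim(\pi k/\tau)^2$. Dilate so that $x_k\sim k^2$. By (d), given $(x_k)_{k>N}$, the first $N$ ordered points have density
$$p_X(u)\propto\Delta(u)^\beta\prod_{i\le N}\prod_{k>N}(1-u_i/x_k)_+^\beta$$
relative to $\nu^{\otimes N}$. This description is preserved by dilations.

Let $X'$ be an independent process with the same properties, and put $Y=(1+\delta)X'$ with δ > 0. With probability tending to one as $N\to\infty$, we have $x_k\le y_k$ for all $k>N$. On that event
$$p_X(u)\,p_Y(v)\le p_X(u\wedge v)\,p_Y(u\vee v).$$
This follows factor by factor from the identity
$$(b'-a)(b-a')-(b-a)(b'-a')=(a'-a)(b-b').$$
By the Holley–Preston theorem [Pr], this inequality implies that $p_X$ is stochastically dominated by $p_Y$.

Let $N\to\infty$ and then $\delta\to0$. For every bounded continuous increasing Φ we get $\mathbb E\Phi(x_1,\dots,x_l)\le\mathbb E\Phi(x'_1,\dots,x'_l)$. By symmetry equality holds, so the laws agree. ∎

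## 5. Proof of Theorem 1

The main task is to verify (A2) without any lower bound on μ away from ξ. We do so by interpolating at a typical sample of the ensemble, which the next lemma controls.

**Lemma 8.** *Let $A,\alpha>0$. Let $P$ be a polynomial with $P(0)=1$ and simple real zeros $x_j$ satisfying*
$$|x_jP'(x_j)|^{-1}\le A\max(|x_j|^\alpha,|x_j|^{4\alpha}).\tag{5.1}$$
*Then $\sum x_j^{-2}\le C$ and $|P(z)|\le Ce^{C|z|}$, where $C$ depends only on $A$ and α.*

**Proof.** Let $s=\min(1,\min|x_j|)$ and $G(z)=P(sz)$. The zeros $y_j=x_j/s$ satisfy $|y_j|\ge1$ and
$$|G'(y_j)|^{-1}\le As^\alpha|y_j|^{1+4\alpha}.\tag{5.2}$$
Put $S=\sum y_j^{-2}$, $a=\lceil3+4\alpha\rceil$ and $T(z)=\prod_{l=1}^a(z+il)$. By (5.2) and $|G(-il)|\ge1$, the residues of $1/(GT)$ have absolute sum at most $C(1+S)$. Hence
$$|G(z)|\ge\frac{c\operatorname{Im}z}{(1+S)(1+|z|)^a}\qquad(\operatorname{Im}z>0).\tag{5.3}$$

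Take $\zeta=\frac12e^{i\pi/8}$. Since $|1-re^{i\pi/4}|^2\le1-r$ for $0\le r\le\frac14$,
$$\frac c{(1+S)^2}\le|G(\zeta)G(-\bar\zeta)|=\prod_j|1-\zeta^2/y_j^2|\le e^{-S/8}.$$
Therefore $S\le C$, and $|G(i)|\le e^{S/2}\le C$.

By (5.3), the function $\log|G(z)|+a\log|z+i|+C$ is positive and harmonic on $\operatorname{Im}z>\frac12$, and its value at $i$ is bounded. Harnack's inequality gives $\log|G(x+iR)|\le CR$ for $|x|\le R$ and $R\ge1$. Monotonicity in $|\operatorname{Im}z|$ then gives $|G(z)|\le Ce^{C|z|}$.

If $s<1$, then some $y_j=\pm1$. Cauchy's estimate gives $|G'(y_j)|\le C$, and (5.2) forces $s\ge c$. Both claims follow. ∎

**Proof of Theorem 1.** Take ξ = 0. The hypotheses give $\mu(\{0\})=0$. Potter's bounds for regularly varying functions, together with the finiteness of μ, give
$$\mu([-R\varepsilon,R\varepsilon])\le Cm(\varepsilon)\max(R^{3\kappa/4},R^{5\kappa/4})\qquad(R>0,\ 0<\varepsilon\le1).\tag{5.4}$$

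*Step 1: interpolation nodes.* For now, let $\varepsilon_n\le1$ be any numbers for which $r_nm(\varepsilon_n)$ is bounded. Put $\nu_n(B)=r_n\mu(\varepsilon_nB)$ and $b_n=0$. Then $\rho_k(t)=r_n^{-k}\rho_{n,k}(\varepsilon_nt)$, and in particular $\rho_1(0)=1$.

Let $P(z)=\prod_{x_j\in X_n}(1-z/x_j)$, so that $|\ell_j(0)|=|x_jP'(x_j)|^{-1}$. By (5.4), the function $\min(|x|^{-\kappa/2},|x|^{-2\kappa})$ has bounded $\nu_n$-integral. By (2.1) at $z=0$ and Markov's inequality, (5.1) holds with probability at least $2/3$, with $\alpha=\kappa/(2\beta)$ and a fixed $A$.

Similarly, for any given $q\in E_n$ and $g\ge0$, with probability at least $2/3$,
$$g(x_j)|q(x_j)\ell_j(0)|^\beta\le3\int g|q|^\beta d\nu_n\quad\text{for all }j.\tag{5.5}$$
So some configuration satisfies both (5.1) and (5.5). For this configuration, Lemma 8 gives
$$\sum x_j^{-2}\le C,\qquad|P(z)|\le C\exp(C|z|^\gamma),\tag{5.6}$$
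with γ = 1. In case (H) we may take $\gamma=\frac12$, because $P(z^2)$ also satisfies the hypotheses of Lemma 8, with exponent 2α. The constants do not depend on $q$ or $g$.

*Step 2: $r_n\to\infty$.* Suppose $r_n$ is bounded along a subsequence. Take $\varepsilon_n=1$ and $g=|x|^{2\beta}$. Lagrange's formula $q(0)=\sum q(x_j)\ell_j(0)$, with (5.5) and (5.6), gives
$$|q(0)|^\beta\le C\int|q|^\beta|x|^{2\beta}d\mu$$
for every real polynomial $q$. But $\delta_0+|x|^{2\beta}\mu$ has an exponential moment, so polynomials are dense in its $L^{\max(1,\beta)}$ space. Approximating $1_{\{0\}}$ gives a contradiction.

By regular variation we can now choose $\varepsilon_n$ as in the theorem. Put $p=1+\kappa$. Then (A1) holds, and (5.4) gives (A3) with $f_0=1$.

*Step 3: proof of (A2).* Let $\|q\|_n\le1$, and choose a configuration as in Step 1 with $g=\omega$. By (5.6), there is a fixed δ > 0 with $|P|\ge\frac12$ on $[-2\delta,2\delta]$.

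Let $d=\lceil 3+2p/\beta\rceil$, and fix $d$ disjoint nondegenerate closed subintervals of $(0,\delta)$. Each has $\nu_n$-mass at least $c$, so it contains a point $t_l$ with $|q(t_l)|\le C$. Put $T=\prod(z-t_l)$.

The residues of $q/(PT)$ at the $t_l$ are bounded. By (5.5), its residue at $x_j$ has modulus at most
$$C|x_j|^{1-d}(1+x_j^2)^{p/\beta}\le Cx_j^{-2}.$$
Thus $q(z)=\sum_a c_aP(z)T(z)/(z-a)$, where $a$ runs over the zeros of $PT$ and $\sum|c_a|\le C$. By the maximum principle,
$$|q(z)|\le C\max_{|\zeta-z|\le2}|P(\zeta)T(\zeta)|\le C\exp(C|z|^\gamma).$$
This proves (A2), and the growth hypothesis of Proposition 6 or 7.

*Step 4: conclusion.* By Proposition 3(a), every subsequential limit has a continuous one-point function equal to 1 at the origin. This excludes the empty process. It also fixes the dilation, since dilating by λ multiplies this value by $\lambda^{-\kappa}$. So the whole sequence converges, and Proposition 3(a) gives convergence of the densities.

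In case (B) the limit is $\Pi_\beta$, which is identified with Sine$_\beta$ at the end of Section 6. In case (H) the limit depends only on β and κ. Taking $d\mu=x^{\kappa-1}e^{-x}dx$ identifies it as Bessel$_{\beta,\kappa}$. ∎

## 6. Proof of Theorem 2

Normalize so that ξ = 0 and $\sigma'(0)=w(0)=1$. Let $U(z)=\int\log|z-t|\,d\sigma(t)$. By [ST, Chapter I], σ has compact support $S$ and $U$ is continuous on ℂ. After adding a constant to $V$, we have $U\le V$ on Σ, with equality on $S$. Fix δ > 0 such that σ′ and $w$ lie in $[\frac12,2]$ on $[-2\delta,2\delta]$.

Put $\sigma_n(B)=n\sigma(B/n)$ and $b_n=\int\frac s{1+s^2}d\sigma_n(s)$. Define
$$u_n(z)=n\big(U(z/n)-U(0)\big)+b_n\operatorname{Re}z=\int\Big(\log\Big|1-\frac zs\Big|+\frac{s\operatorname{Re}z}{1+s^2}\Big)d\sigma_n(s).$$
The measure $\sigma_n$ has mass $n$. On $[-2\delta n,2\delta n]$ its density is at most 2, and it tends to 1 locally uniformly. Consequently
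$$u_n(z)\to\pi|\operatorname{Im}z|\ \text{ locally uniformly},\qquad|u_n(z)|\le C(1+|z|)\log(2+|z|).$$
For the bound, use the integral when $|z|\le\delta n/2$. Otherwise use the first expression and $|b_n|\le C\log n$.

The rescaled ensemble has the form of Section 2, with
$$d\nu_n=e^{-\beta u_n(x)}e^{-\beta n(V-U)(x/n)}w(x/n)\,dx\quad\text{on }n\Sigma .$$
This density tends to 1 locally uniformly, and (A1) holds. Take $p=1+2\beta$.

*Step 1: a crude bound.* Let $\|q\|_n=1$. We claim that $\log|q|-u_n\le n\eta_n$ on ℂ, where $\eta_n\downarrow0$ does not depend on $q$.

Write $|q(z)|e^{-u_n(z)}=|Q(z/n)|e^{-nU(z/n)}$ with $\deg Q<n$. By the maximum principle, $|Q|e^{-nU}$ attains its maximum $B$ at a point of $S$. Given ε > 0, take an interval in Σ containing this point, of length depending only on ε, on which $V$ varies by at most ε.

By the Remez inequality, $|Q|$ is at least $e^{-\varepsilon n}$ times its maximum over this interval on a set of measure at least $c(\varepsilon)$. Since $w>0$ almost everywhere, the integral of $w$ over that set is at least $c'(\varepsilon)>0$. Hence
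$$1=\|q\|_n^\beta\ge c''(\varepsilon)\,n^{-2p}e^{-2\beta\varepsilon n}B^\beta,$$
which proves the claim.

*Step 2: proof of (A2).* In the upper half-plane, the function
$$h=\beta(\log|q|-u_n)-(2p-2)\log|z+i|$$
is subharmonic and at most $\beta n\eta_n$. Also $\int_{-\delta n}^{\delta n}e^{h}(1+x^2)^{-1}dx\le2$.

Let $H$ be the Poisson integral of $h^+1_{[-\delta n,\delta n]}$. Jensen's inequality gives
$$e^{H(z)}\le C(1+|z|^2)/\operatorname{Im}z.$$
In the half-disc of radius $\delta n$, the harmonic measure of the arc seen from $z$ is at most $C|z|/n$. So $h(z)\le H(z)+C\eta_n|z|$ there. By Step 1, the same bound holds outside the half-disc.

Reflect in ℝ, and average $\log|q|$ over unit discs to remove the integrable singularity $\log(1/|\operatorname{Im}z|)$. This yields
$$|q(z)|\le C(1+|z|)^{2p/\beta}\exp\Big(\max_{|\zeta-z|\le1}u_n(\zeta)+C\eta_n|z|\Big).$$
So (A2) holds, and every limit function has exponential type at most π.

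*Step 3: limit functions of type close to π.* Let λ be the average, over $a\in[\delta/2,\delta]$, of the arcsine laws on $[-a,a]$. Its density is bounded, and continuous at 0. The function $\psi(z)=\int\log|1-z/t|\,d\lambda(t)$ is an average of Green functions. Therefore $\psi\ge0$, and $\psi(x)\ge c$ for real $|x|\ge\delta$. Also $n\psi(i/n)\le C$.

For small ε > 0, the measure $\tilde\sigma=\sigma-\varepsilon\lambda$ is positive, has mass $1-\varepsilon$, and has density $\vartheta=1-O(\varepsilon)$ at 0. Let $\Phi_n$ be the distribution function of $n\tilde\sigma(\cdot/n)$, normalized by $\Phi_n(0)=0$.

For each half-integer in the range of $\Phi_n$, choose one preimage, and let $Q_n$ be a real polynomial with exactly these zeros. Then $\deg Q_n<n$, and the signed counting function of the zeros differs from $\Phi_n$ by at most 1. Normalize $q_n=e^{b_nz}Q_n$ by $|q_n(i)|=1$ and $q_n(0)>0$.

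For real $x$, the function $s\mapsto\log|(x+i-s)/(i-s)|$ vanishes at infinity and has total variation at most $4\log(1+|x|)$. Integration by parts therefore gives
$$\log|q_n(x)|\le\log|q_n(x+i)|\le u_n(x+i)-\varepsilon n\psi(x/n)+4\log(1+|x|)+C.$$
For $|x|\le\delta n$, the density bound gives $u_n(x+i)-u_n(x)\le C$. For $|x|>\delta n$, this difference is $o(n)$ by uniform continuity of $U$, and is absorbed by $\varepsilon n\psi(x/n)$. Thus
$$|q_n(x)|\le C(1+|x|)^4e^{u_n(x)},$$
and the sequence $q_n$ is bounded.

Its zeros converge to $(\mathbb Z+\frac12)/\vartheta$. By Step 2 and the product formula in (C), $q_n\to\cos(\pi\vartheta z)/\cosh(\pi\vartheta)$. This proves (A3).

*Step 4: conclusion.* Propositions 3 and 6 now apply. Step 2 and Proposition 3(b) give $\tau\le\pi$. Step 3 and Proposition 3(c) give $\tau\ge\pi\vartheta$ for every small ε. So τ = π, and every subsequential limit is $\Pi_\beta$. The densities converge by Proposition 3(a).

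Finally, the Gaussian ensemble satisfies the hypotheses of Theorem 2, and its limit is Sine$_\beta$ by [VV]. Hence $\Pi_\beta=\mathrm{Sine}_\beta$. This completes the proofs of both theorems. ∎
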